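# Inelastic collision of bubbles for the energy critical Schrödinger and bi-harmonic Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider radial solutions of the focusing energy critical Schrödinger equation in dimension $N\ge 9$ and of its biharmonic counterpart in dimension $N\geq17$. We prove that a solution which converges to a sum of bubbles in both time directions is stationary. In particular, the known two-bubble solutions do not collide elastically. We also determine the phases and the scales of every pure multi-bubble in these dimensions.

## 1. Introduction

This paper concerns radial solutions of
$$
i\partial_tu-(-\Delta)^mu+|u|^pu=0\ \text{ in }\mathbb R^N,\qquad m\in\{1,2\},\quad p=\frac{4m}{N-2m}. \tag{1.1}
$$
For $m=1$ this is the energy critical NLS, and for $m=2$ it is the energy critical biharmonic NLS. The conserved energy
$$E(u)=\frac12\|u\|_{\dot H^m}^2-\frac1{p+2}\int|u|^{p+2}dx$$
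is invariant under $v_\lambda(x)=\lambda^{-D}v(x/\lambda)$, where $D=(N-2m)/2$. A *bubble* is a stationary solution $e^{i\theta}W_\lambda$, where $W=W(0)(1+|x|^2)^{-D}>0$ solves $(-\Delta)^mW=W^{1+p}$.

The dynamics below the energy $E(W)$ was studied in [KM] for $m=1$ and in [MXZ, BL] for $m=2$. For $m=1$, the level $E(W)$ was treated in [DM, LZ]. At higher energies, the soliton resolution conjecture predicts that a bounded solution splits into bubbles and radiation. The solutions without radiation are the following.

Let $(T_-,T_+)$ be the maximal interval of existence of $u$, and let $J\geq1$. We call $u$ a *pure $J$-bubble in the future* if, for some $\theta_j(t)\in\mathbb R$ and $\lambda_j(t)>0$,
$$
\Big\|u(t)-\sum_{j=1}^Je^{i\theta_j(t)}W_{\lambda_j(t)}\Big\|_{\dot H^m}+\sum_{j<J}\frac{\lambda_{j+1}(t)}{\lambda_j(t)}\to0\quad\text{as }t\to T_+ . \tag{1.2}
$$
We call it a *pure $J$-bubble in the past* if $\bar u(-t)$ is one in the future. For $m=1$, pure two-bubbles were constructed by Jendrej [J] when $N\ge7$, and by Jendrej, Li and Xu [JLX] when $N=6$. For $m=2$ and $N\geq 13$, they were constructed by Casteras, Holopainen and Monsaingeon [CHM]. These constructions give no information in the other time direction, where the bubbles approach each other.

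For wave equations, the absence of elastic collisions is the mechanism behind radial soliton resolution. It was proved for two-bubble wave maps by Jendrej and Lawrie [JL1], and for the radial critical wave equation in [DKM, JL2], among other works. Those proofs use channels of energy, or a virial identity controlling $\|\partial_tu\|_{L^2}^2$. Neither tool is available for (1.1): the speed of propagation is infinite, and the virial has no sign above $E(W)$. Our main result is the Schrödinger analogue of these theorems.

**Theorem 1.1.** *Let $m\in\{1,2\}$ and $N>8m$. If a radial solution of (1.1) is a pure multi-bubble both in the past and in the future, then $u\equiv e^{i\theta}W_\lambda$ for some constants $\theta,\lambda$.*

**Corollary 1.2.** *Let $N>8m$ and let $u$ be a pure $J$-bubble in the past, with $J\ge2$; for instance, a solution from [J] or [CHM]. Then $u$ is not a pure multi-bubble in the future. If $T_+=\infty$ and $u(t)-e^{-it(-\Delta)^m}v$ satisfies (1.2) with $J'\geq0$ bubbles for some $v\in\dot H^m$, then $J'<J$ and $\frac12\|v\|_{\dot H^m}^2\ge E(W)$.*

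The proof requires the exact behaviour of pure multi-bubbles in one time direction. Set
$$\gamma_j=(1-p)^{1-j}-1,\qquad\gamma=\gamma_2=\frac{4m}{N-6m},\qquad C_0=\frac{2W(0)}{\|W\|_{L^2}^{2}}\int W^{1+p}dx .$$

**Theorem 1.3.** *Let $N>8m$ and let $u$ be a pure $J$-bubble in the future. Then $T_+=\infty$, each $e^{i\theta_j(t)}$ converges, and*
$$e^{i(\theta_{j+1}-\theta_j)}\to-i,\qquad t^{\gamma_j}\lambda_j(t)^{2m}\to c_j>0,\qquad c_{j+1}=\big(\gamma_{j+1}c_j^{1/p}/C_0\big)^{\gamma}.$$

For $m=J=2$ and $N\ge17$, this proves the rigidity conjectured in [CHM], modulo the symmetries of the equation. Our constant differs from theirs by the factor $W(0)$ in $C_0$.

The obstruction behind Theorem 1.1 is the following. At large distance, $u$ looks like a linear wave emitted by a point source of strength $\int|u|^pu\,dx$. The inner bubbles hold a mass of order $|t|^{-\gamma}$, which they take from the outer one. If $u$ were pure at both ends, the source would therefore behave like $c(1-b|t|^{-\gamma})$ as $t\to\pm\infty$, with $b>0$. A source which does not radiate has its time frequencies on a half-line. This is incompatible with the even tail $|t|^{-\gamma}$, unless $\gamma$ is an even integer. No information about the collision itself is needed.

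The condition $N>8m$ means $\gamma<2$. The dimensions $6\le N\le8$ for $m=1$ and $13\leq N\le16$ for $m=2$ are not covered. They include all those in which $\gamma$ is an even integer. We do not decide whether the solution scatters or blows up after the collision.

The modulation set-up of Section 3 is that of [J, CHM]. In Section 4 we control the remainder by a smoothing estimate, in the spirit of [GNT], instead of the energy. This needs the absence of embedded eigenvalues, which is due to Kim [K] for $m=1$. We give a proof that also covers $m=2$, by counting sign changes as in [GK, MPS]. Section 5 proves Theorem 1.3. Section 6 proves Theorem 1.1, using the incoming/outgoing decomposition of Enss [E] (see also [KTV]). Martel and Merle [MM] detected inelasticity from explicit slow tails for the wave equation. A link between slowly moving stationary states and low frequency radiation also appears in [CH].

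## 2. Preliminaries

From now on $N>8m$, so that $p<2/3$. We write
$$r=|x|,\quad H=(-\Delta)^m,\quad S(t)=e^{-itH},\quad f(z)=|z|^pz,\quad\kappa=1/p,\quad\Lambda=D+x\cdot\nabla,$$
and $(v,w)=\int v\bar w$, $\langle v,w\rangle=\operatorname{Re}(v,w)$, $\mathcal E=\dot H^m_{\rm rad}$. We set $B_R=\{r<R\}$ and $A_R=\{R\le r<2R\}$; sums over $R$ are dyadic. Note that $pD=2m$.

The radial Sobolev inequality, Hardy's inequality and the dispersive estimate (see [BKS] for $m=2$) read
$$
\|r^Dv\|_{\infty}+\|r^{-m}v\|_2+\|r^{1-m}\nabla v\|_2\lesssim\|v\|_{\mathcal E},\qquad\|S(t)\|_{L^1\to L^\infty}\lesssim|t|^{-N/2m}. \tag{2.1}
$$
The kernel of $S(t)$ is smooth for $t\ne0$. Distinguishing $|w|\le|z|/2$ from $|w|>|z|/2$ gives, for $z\neq0$,
$$
\begin{aligned}
|f'(z+w)-f'(z)|&\lesssim\min(|w|^p,|z|^{p-1}|w|),\\
|z|\,|f'(z+w)-f'(z)-f''(z)w|&\lesssim|w|^{1+p},\\
|z|\,|f(z+w)-f(z)-f(w)-f'(z)w|&\lesssim\max(|z|,|w|)\min(|z|,|w|)^{1+p}.
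\end{aligned}\tag{2.2}
$$

Let $L_+=H-(1+p)W^p$ and $L_-=H-W^p$. Put $y=(1+r^2)^{-1}$, and let $Q_n$ be the orthonormal polynomials for $d\nu=(y(1-y))^{N/2-1}dy$ on $(0,1)$. These are the zonal harmonics of $\mathbb S^N$. By stereographic projection [B], the functions $WQ_n(y)$ form an orthogonal basis of $\mathcal E$, and
$$
H(WQ_n)=\mu_nW^{1+p}Q_n,\qquad\mu_n=\prod_{k=-m}^{m-1}\frac{n+N/2+k}{N/2+k}. \tag{2.3}
$$
As $\mu_0=1$ and $\mu_1=1+p$, the kernels of $L_-$ and $L_+$ in $\mathcal E$ are spanned by $W$ and $\Lambda W$ respectively. Also $\langle W,\Lambda W\rangle=-m\|W\|_2^2$.

Let $X$ and $Y$ be the spaces of radial functions vanishing at infinity, with norms
$$\|v\|_X=\|r^{1-2m}\nabla v\|_2,\qquad\|F\|_Y=\|r\nabla F\|_2 .$$
By Hardy's inequality, $\|r^{-2m}v\|_2\lesssim\|v\|_X$ and $\|F\|_2\lesssim\|F\|_Y$. Define $\Pi[a,b]$ by $\nabla\Pi[a,b]v=1_{a\le r\le b}\nabla v$. It is an orthogonal projection in both spaces. The operator
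$$\mathcal DF(t)=-i\int_t^\infty S(t-s)F(s)\,ds$$
solves $i\partial_tv-Hv+F=0$. It acts on $e^{-i\tau t}F(x)$ as $\mathcal R(\tau)=(H-\tau+i0)^{-1}$.

**Lemma 2.1.** *We have $\|S(t)v\|_{L^2_tX}\lesssim\|v\|_{\mathcal E}$ and $\|\mathcal DF\|_{L^2_tX}\lesssim\|F\|_{L^2_tY}$. Moreover, uniformly in $\tau$,*
$$
\|\Pi[R,2R]\,\mathcal R(\tau)\,\Pi[R',2R']\|_{Y\to X}\lesssim\min(R/R',R'/R)^{1/2}, \tag{2.4}
$$
*and the same bound holds for $\mathcal D$ from $L^2_tY$ to $L^2_tX$. Finally,*
$$
\|\Pi[R,2R]S(t)\Pi[R',2R']\|_{Y\to X}\lesssim R^{1-2m}R'^{-1}\min\big(1,(RR')^{N/2}|t|^{-N/2m}\big), \tag{2.5}
$$
*and this operator is Hilbert–Schmidt for $t\neq0$.*

*Proof.* The first bound is the case $a=2m-1$ of the smoothing estimate $\|r^{-a}|\nabla|^{m-a}S(t)\phi\|_{L^2_{t,x}}\lesssim\|\phi\|_2$, valid for $\frac12<a<\frac N2$; see [RS]. The last assertion follows from (2.1).

For (2.4) it suffices, by duality and scaling, to show that
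$$\|1_{B_1}(H-z)^{-1}1_{B_{R'}}\|_{L^2\to L^2}\lesssim R'^{1/2}\qquad (R'\ge1,\ z\notin[0,\infty)).$$
Let $|z|=k^{2m}$. The Agmon–Hörmander estimate [AH] states that
$$\|1_{B_R}(H-z)^{-1}1_{B_{R'}}\|\lesssim k^{1-2m}(RR')^{1/2}\qquad(R,R'\ge1/k).$$
This settles the case $k\ge1$. If $k<1$, insert a smooth cut-off to $|\xi|\lesssim k$, equal to $1$ for $|\xi|\leq 2k$. The complementary part has kernel $O(|x|^{2m-N})$ and contributes $O(1)$. For the localized part, Bernstein's inequality and the preceding estimate give
$$k^{N/2}\|\langle kx\rangle^{-N}(H-z)^{-1}1_{B_{R'}}\|\lesssim k^{N/2+1/2-2m}\max(R',1/k)^{1/2}\lesssim R'^{1/2}.$$
The bounds on $\mathcal D$ follow by Plancherel's theorem in time and summation of the blocks. ∎

Solutions are those given by the Cauchy theory [KV, P]. They are unique, lie in $C_t\mathcal E$, conserve the energy, and can be continued if they converge in $\mathcal E$. The endpoint Strichartz estimate gives $\nabla u\in L^2_{t,\rm loc}L^q$ with $q=2N/(N-4m+2)$. By (2.1), $r|u|^p\lesssim|u|^{(2m-1)/D}\in L^{N/(2m-1)}$. Hölder's inequality then gives $f(u)\in L^2_{t,\rm loc}Y$, and Lemma 2.1 gives $u\in L^2_{t,\rm loc}X$.

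## 3. Modulation analysis

In Sections 3–5, $u$ satisfies (1.2), and $o(1)$ refers to $t\to T_+$. We set
$$w_j=W_{\lambda_j},\quad U_j=e^{i\theta_j}w_j,\quad U=\sum_jU_j,\quad g=u-U,\quad V_j=f'(U_j),\quad I_j=\lambda_j^{2m}.$$
For $j<k$, let $\varepsilon_{jk}=\varepsilon_{kj}=(\lambda_k/\lambda_j)^D$ and $\Omega_{jk}=\Omega_{kj}=\max(w_j,w_k)^p\min(w_j,w_k)$. Finally, put
$$\varepsilon_j=\varepsilon_{j,j+1},\quad\varepsilon_0=\varepsilon_J=0,\quad\alpha_j=\theta_{j+1}-\theta_j,\quad\Theta=\sum_j\frac{\varepsilon_j}{I_j},\quad\Xi^2=\sum_j\frac{\varepsilon_j^{1+p/2}}{I_j}.$$
Since $I_{j+1}=I_j\varepsilon_j^p$ and $p<2/3$, we have $\varepsilon_j^2/I_{j+1}\le\Xi^2=o(\Theta)$.

**Lemma 3.1.** *For $j<k$,*
$$\int w_jw_k\lesssim I_j\varepsilon_{jk},\qquad\int\max(w_j,w_k)\min(w_j,w_k)^{1+p}\lesssim\varepsilon_{jk}^{1+p/2},$$
$$\|\Omega_{jk}\|_2^2\lesssim I_j^{-1}\varepsilon_{jk}^{1+p/2},\qquad\|r^{2m}\Omega_{jk}\|_2^2\lesssim I_k\varepsilon_{jk}^{1+p/2}.$$

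*Proof.* Take $\lambda_j=1$ and $\lambda_k=\lambda$, so that $w_k\approx\lambda^D(\lambda+r)^{-2D}$. The first bound follows from $r^{-2D}W\in L^1$. We have $w_j\approx1\lesssim w_k$ for $r\le\sqrt\lambda$, and $w_k\lesssim w_j$ otherwise. Since $N>8m$, the other three integrals are dominated by the region $r\approx\sqrt\lambda$. They are $O(\lambda^{N/2})$, $O(\lambda^{N/2})$ and $O(\lambda^{N/2+2m})$ respectively, and $\lambda^{N/2}=\varepsilon_{jk}^{1+p/2}$. ∎

As $r^mW\in L^2$, we have $\int w_j|g|\lesssim I_j\|g\|_{\mathcal E}$. Also $I_j^{-1}\int w_jw_k=o(1)$ for all $k\neq j$. By the implicit function theorem, as in [J], we may therefore change $\theta_j$ (modulo $2\pi$) and $\log\lambda_j$ by $o(1)$ so that they are $C^1$ near $T_+$ and
$$\langle U_j,g\rangle=\langle i\Lambda U_j,g\rangle=0. \tag{3.1}$$
Here $\Lambda U_j=e^{i\theta_j}(\Lambda W)_{\lambda_j}$. Let $\beta_j=|\theta_j'|+|I_j'|/I_j$.

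**Proposition 3.2.** *We have $I_j\beta_j=o(1)$ and*
$$
\begin{aligned}
I_j'&=C_0(\varepsilon_{j-1}\sin\alpha_{j-1}-\varepsilon_j\sin\alpha_j)+e_j,\\
I_j\theta_j'&=\kappa C_0(\varepsilon_{j-1}\cos\alpha_{j-1}-\varepsilon_j\cos\alpha_j)+\tilde e_j,
\end{aligned}\tag{3.2}
$$
*where $|e_j|+|\tilde e_j|\lesssim o(\varepsilon_{j-1}+I_j\Theta)+I_j\|g\|_X^2$. Furthermore,*
$$i\partial_tg-Hg+\sum_jV_jg+\Psi=0,\qquad\|\Psi\|_Y\lesssim\Xi+o(\|g\|_X). \tag{3.3}$$

*Proof.* Let $Z\in\{U_j,i\Lambda U_j\}$, so that $|Z|\lesssim w_j$ and $(H-V_j)(iZ)=0$. Differentiating (3.1) gives
$$\sum_k\langle Z,\partial_tU_k\rangle-\langle\partial_tZ,g\rangle=\Big\langle Z,i\Big(f(u)-\sum_kf(U_k)-V_jg\Big)\Big\rangle. \tag{3.4}$$
For the two choices of $Z$, the term $k=j$ equals $\frac12\|W\|_2^2I_j'$ and $-m\|W\|_2^2I_j\theta_j'$ respectively. We first estimate the right-hand side.

**Interaction of the bubbles.** By (2.2),
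$$w_j\Big|f(U)-\sum_kf(U_k)-V_j\sum_{k\ne j}U_k\Big|\lesssim\sum_{k\neq j}\max(w_j,w_k)\min(w_j,w_k)^{1+p}+\sum_{\substack{k<l\\k,l\neq j}}w_j(w_kw_l)^{\frac{1+p}2}.$$
We claim that the integral of this is $o(\varepsilon_{j-1}+\varepsilon_j)$. For the first sum, use Lemma 3.1. If $k,l$ lie on the same side of $j$, the Cauchy–Schwarz inequality gives $O((\varepsilon_{jk}\varepsilon_{jl})^{1/2})$, which suffices. If $k<j<l$, take $\lambda_j=1$. Then $w_k\lesssim\varepsilon_{j-1}$ and $w_l\lesssim\varepsilon_jr^{-2D}$, which gives $O((\varepsilon_{j-1}\varepsilon_j)^{(1+p)/2})$. This proves the claim.

Put $a_0=W(0)\int W^{1+p}$. Using $V_j(iZ)=H(iZ)$ and dominated convergence, we find
$$
\begin{aligned}
\langle U_j,iV_jU_k\rangle&=-(a_0+o(1))\,\varepsilon_{jk}\sin(\theta_k-\theta_j),\\
\langle i\Lambda U_j,iV_jU_k\rangle&=\operatorname{sign}(k-j)(Da_0+o(1))\,\varepsilon_{jk}\cos(\theta_k-\theta_j).
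\end{aligned}
$$
For $k<j$ we used $\int f'(W)\Lambda W=-D\int W^{1+p}$. The indices $k=j\pm1$ give the main terms of (3.2), and the others give $o(\varepsilon_{j-1}+\varepsilon_j)$.

**Terms containing $g$.** By (2.2),
$$\int w_j|f(u)-f(U)-V_jg|\lesssim q_j:=\int w_j^p|g|^2+\sum_{k\ne j}\int\Omega_{jk}|g| .$$
We have $w_j^p\lesssim\min(r^{-2m},\lambda_j^mr^{-3m},I_jr^{-4m})$. With Hardy's inequality and Lemma 3.1, this gives
$$q_j=o(1),\qquad q_j=o(\lambda_j^m\|g\|_X),\qquad q_j\lesssim I_j\|g\|_X^2+o(\varepsilon_{j-1}+\varepsilon_j).$$

**Inverting the system.** Since $|\langle\partial_tZ,g\rangle|=o(I_j\beta_j)$, identity (3.4) gives (3.2) with
$$|e_j|+|\tilde e_j|\lesssim o(\varepsilon_{j-1}+\varepsilon_j)+q_j+\sum_{k<j}\varepsilon_{jk}I_k\beta_k+\sum_{k>j}\varepsilon_{jk}I_j\beta_k. \tag{3.5}$$
The last two sums are $o(\sum_k I_k\beta_k)$, so $I_j\beta_j=o(1)$. After division by $\lambda_j^m$ they are $o(\sum_k\lambda_k^m\beta_k)$, so
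$$\sum_j\lambda_j^m\beta_j\lesssim\Xi+o(\|g\|_X). \tag{3.6}$$
The sum over $k<j$ in (3.5) is now $o(\varepsilon_{j-1})$. The sum over $k>j$ is at most $I_j\Sigma$, where $\Sigma=\sum_k\varepsilon_{k-1}\beta_k$. Thus
$$\beta_j\lesssim\varepsilon_{j-1}/I_j+\Theta+\|g\|_X^2+\Sigma.$$
Multiplying by $\varepsilon_{j-1}$ and summing gives $\Sigma=o(\Theta+\|g\|_X^2)$. This proves the bound on $e_j$ and $\tilde e_j$.

**The source.** We have $\Psi=\Psi_0+i\sum_j\partial_tU_j$, where $\Psi_0=f(u)-\sum_j(f(U_j)+V_jg)$. Since $\|\partial_tU_j\|_Y\lesssim\lambda_j^m\beta_j$, the second part is controlled by (3.6). For the first,
$$\nabla\Psi_0=\Big(f'(u)-\sum_jV_j\Big)\nabla g+\sum_j\big(f'(u)-f'(U_j)-f''(U_j)g\big)\nabla U_j .$$
The coefficient of $\nabla g$ is $O(|g|^p+\sum_{j\ne k}\min(w_j,w_k)^p)$, which is $o(1)r^{-2m}$ uniformly in $r$. In the second sum, use $r|\nabla U_j|\lesssim w_j$ and (2.2), separating $|g|\le w_j/2$ from $|g|>w_j/2$. This gives
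$$r|\nabla\Psi_0|\lesssim o(1)r^{1-2m}|\nabla g|+|g|^{1+p}+\sum_{j<k}\Omega_{jk}.$$
Now (2.1) and Lemma 3.1 yield (3.3). ∎

## 4. Invertibility of the linearized flow

Our goal here is Proposition 4.3, which bounds $g$ in $L^2_tX$. We first exclude embedded eigenvalues.

**Lemma 4.1.** *Let $\tau>0$. If radial Schwartz functions satisfy $L_+v_1=\tau v_2$ and $L_-v_2=\tau v_1$, then $v_1=v_2=0$.*

*Proof.* **A cyclic recurrence.** We may assume that $v_1,v_2$ are real. Write
$$v_i=Wu_i(y),\qquad L_+v_1=W^{1+p}h_1(y),\qquad L_-v_2=W^{1+p}h_2(y).$$
The functions $u_i,h_i$ are smooth on the sphere and flat at $y=0$. Hence their coefficients in the basis $(Q_n)$ decay faster than any power of $n$. Since $W^p=cy^{2m}$, the equations and (2.3) give
$$cy^{2m}h_1=\tau u_2,\quad cy^{2m}h_2=\tau u_1,\quad(h_1)_n=(\mu_n-\mu_1)(u_1)_n,\quad(h_2)_n=(\mu_n-\mu_0)(u_2)_n .$$

Let $Q_n^j$ be the orthonormal polynomials for $y^jd\nu$, normalized by $Q_n^j(0)>0$. The contiguous relations for Jacobi polynomials are
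$$yQ_n^{j+1}=a_nQ_n^j-b_nQ_{n+1}^j,\qquad Q_n^j=a_nQ_n^{j+1}-b_{n-1}Q_{n-1}^{j+1}.$$
Here $Q^{j+1}_{-1}=0$, and $a_n,b_n>0$ depend on $j$ and equal $\frac12+O(1/n)$. Set $h^j_n=\int hQ_n^jy^jd\nu$. Then
$$h_n^{j+1}=a_nh_n^j-b_nh^j_{n+1},\qquad(yh)^j_n=a_nh_n^{j+1}-b_{n-1}h_{n-1}^{j+1}.$$
So multiplication by $y^{2m}$ consists of $2m$ forward differences followed by $2m$ backward ones.

We obtain rapidly decaying sequences $(\zeta_n^k)_{n\geq0}$, indexed by $k\in\mathbb Z/8m\mathbb Z$. The sequences $\zeta^0$ and $\zeta^{4m}$ are the coefficients of $h_1$ and $h_2$, and
$$\zeta_n^{k+1}=d_n^k\big(a_n^k\zeta_n^k-b_n^k\zeta^k_{n\pm1}\big),\qquad\zeta_{-1}^k=0, \tag{4.1}$$
with $a_n^k,b_n^k>0$ equal to $\frac12+O(1/n)$. There are $4m$ forward steps (sign $+$) and $4m$ backward steps (sign $-$). All the $d^k_n$ equal $1$, except in two backward steps:
$$d_n^{4m-1}=\tfrac c\tau(\mu_n-\mu_0),\qquad d_n^{8m-1}=\tfrac c\tau(\mu_n-\mu_1).$$
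If one sequence is finitely supported, then all are. In that case $h_1,h_2$ are polynomials which are flat at $0$, and we are done. Assume that none is finitely supported.

**Counting sign changes.** For a nonzero finite sequence $z$, let $s(z)$ be its number of sign changes after deleting zeros. Let $\sigma(z)$ be the sign of its last nonzero term. Inserting, between two consecutive terms, a positive combination of them changes neither $s$ nor $\sigma$. A nonzero subsequence $z'$ of the enlarged sequence therefore satisfies
$$s(z')\le s(z)-1_{\sigma(z')\ne\sigma(z)}. \tag{4.2}$$

Fix $n$ large, and let $s_k,\sigma_k$ be the values of $s,\sigma$ for $((-1)^i\zeta_i^k)_{0\le i\le n}$. Ignore the factors $d^k$ for a moment. A backward step gives
$$s_{k+1}\le s_k-1_{\sigma_{k+1}\ne\sigma_k}$$
by (4.2). For a forward step, apply (4.2) to the new sequence without its last term, and then restore this term. This gives
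$$s_{k+1}\le s_k+1_{\sigma_{k+1}\ne\sigma_k}=s_k+1-1_{\sigma_{k+1}=\sigma_k}.$$
The factors $d^k$ do not affect the last sign when $n$ is large. The factor $d^{4m-1}$ is nonnegative, so it creates no sign change. The factor $d^{8m-1}$ is negative only at the index $0$, so it creates at most one.

Choose signs $\varsigma_k$ which flip at forward steps and are unchanged at backward steps. Summing around the cycle shows that $(\varsigma_k\sigma_k)_k$ has at most $4m+1$ cyclic sign changes. This number is even. Hence, for all large $n$,
$$(\varsigma_k\zeta_n^k)_k\ \text{ has at most $4m$ cyclic sign changes, zeros being deleted.} \tag{4.3}$$

**Behaviour for large $n$.** Put $\xi_n^k=\varsigma_k\hat c_kn^{e_k}\zeta_n^k$ with $\hat c_k>0$. Take $e_{k+1}=e_k+\frac12$ at the ordinary steps, and $e_{k+1}=e_k+\frac12-2m$ at the two exceptional ones. This is consistent around the cycle. Since $\mu_n=Cn^{2m}(1+O(1/n))$, a suitable choice of the $\hat c_k$ turns (4.1) into
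$$\xi_{n+1}=\xi_n+\varkappa n^{-1/2}\mathsf C\xi_n+O(n^{-1}|\xi_n|),\qquad(\mathsf C\xi)^k=\xi^{k+1},\quad\varkappa>0 .$$
Let $\mathsf P$ be the orthogonal projection onto the span of the vectors $(e^{2\pi ilk/8m})_k$ with $|l|\le2m$. The corresponding eigenvalues of $\mathsf C$ have nonnegative real part.

If a nonzero vector satisfies (4.3), some trigonometric polynomial of degree at most $2m$ has the same sign as it at each of its nonzero entries. So it is not in $\ker\mathsf P$. These vectors, together with $0$, form a closed cone, whence $|\xi_n|\lesssim|\mathsf P\xi_n|$. It follows that
$$|\mathsf P\xi_{n+1}|\ge(1-C/n)|\mathsf P\xi_n|.$$
Therefore $|\xi_n|\gtrsim n^{-C}$, which contradicts the rapid decay. ∎

Let $V=f'(W)$, $\ell(v)=(\langle W,v\rangle,\langle i\Lambda W,v\rangle)$ and $\Pi=\Pi[1/M,M]$. The map $\ell$ is bounded on $X$, because $r^{2m}W\in L^2$ when $N>8m$. The quantity
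$$\delta_M=\|V-\Pi V\Pi\|_{X\to Y}+\sup_\tau\|(1-\Pi)\mathcal R(\tau)\Pi V\Pi\|_{X\to X}+\|\ell(1-\Pi)\|$$
tends to $0$ as $M\to\infty$. Indeed,
$$r|\nabla(Vv)|\lesssim r^{2m}W^p\,(r^{1-2m}|\nabla v|+r^{-2m}|v|),$$
and $r^{2m}W^p$ vanishes at $0$ and at infinity. On $[1/M,M]$, the function $(1-\Pi)v$ is a constant of size $O(M^{2m-N/2}\|v\|_X)$. These two facts handle the first term. The second then follows from (2.4), on replacing $V$ by its truncation at $\sqrt M$. The third is small since $\Pi\to1$ strongly.

**Lemma 4.2.** *For $M$ large, and with a constant independent of $M$, every $v=\Pi v\in L^2_tX$ satisfies*
$$\|v\|_{L^2_tX}\lesssim\|v-\Pi\mathcal D\Pi Vv\|_{L^2_tX}+\|\ell(v)\|_{L^2_t}.$$

*Proof.* As $\delta_M\to0$, it suffices to prove the estimate without the projections. Take the Fourier transform in time of the pair $(v,\bar v)$. Then $\mathcal DV$ becomes the operator on $X\times X$
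$$\mathcal B(\tau)(\phi,\psi)=\big((H-\tau+i0)^{-1}F_1,\ (H+\tau-i0)^{-1}F_2\big),$$
where
$$F_1=W^p\big(\phi+\tfrac p2(\phi+\psi)\big),\qquad F_2=W^p\big(\psi+\tfrac p2(\phi+\psi)\big).$$
By (2.5), its truncations by $\Pi$ are Fourier transforms of integrable functions with values in the compact operators. They converge to $\mathcal B$ uniformly in $\tau$. So $\mathcal B(\tau)$ is compact, is norm continuous, and tends to $0$ as $|\tau|\to\infty$. By the Fredholm alternative and Plancherel's theorem, it remains to show that a fixed point of $\mathcal B(\tau)$ with $(\phi+\psi,W)=(\phi-\psi,\Lambda W)=0$ vanishes.

Note that $\langle x\rangle^{2m}F_i\in L^2$. If $\tau=0$, this gives $\phi,\psi\in\mathcal E$, with $\phi+\psi\in\ker L_+$ and $\phi-\psi\in\ker L_-$. Both vanish, since $\langle W,\Lambda W\rangle\neq0$.

By symmetry we may now assume $\tau>0$. Both $(F_1,\phi)+(F_2,\psi)$ and $(F_2,\psi)$ are real. Hence $\operatorname{Im}(F_1,\mathcal R(\tau)F_1)=0$, that is, $\widehat F_1=0$ on $\{|\xi|^{2m}=\tau\}$. For such $F_1$, Agmon's theorem [A, Theorem 3.2] states that $\langle x\rangle^sF_1\in L^2$ with $s>1/2$ implies $\langle x\rangle^{s-1}\mathcal R(\tau)F_1\in L^2$. The operator $(H+\tau)^{-1}$ preserves polynomial weights, and $W^p$ gains $4m$ powers. By iteration and elliptic regularity, $\phi$ and $\psi$ are Schwartz functions. Lemma 4.1 applies to $v_1=\phi+\psi$ and $v_2=\phi-\psi$. ∎

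**Proposition 4.3.** *There exist $L>0$ and $T_0<T_+$ such that, for $T_0\le T<T'<T_+$,*
$$\int_T^{T'}\|g\|_X^2\lesssim\|g(T')\|_{\mathcal E}^2+\int_T^{T'}\Xi^2+\min\Big(1,\int_T^{\min(T',\,T+LI_1(T))}\|g\|_X^2\Big).$$

*Proof.* Write $\|\cdot\|$ for the norm of $L^2_tX$, and let $g^\sharp=1_{[T,T']}g$, which has finite norm. Here $o(1)$ refers to $T_0\to T_+$. By (3.3), Duhamel's formula and Lemma 2.1, for $t\geq T$,
$$g^\sharp=G+\sum_k\mathcal DV_kg^\sharp,\qquad\|G\|\lesssim\|g(T')\|_{\mathcal E}+\|\Xi\|_{L^2(T,T')}+o(1)\|g^\sharp\|. \tag{4.4}$$
Let $\Pi_j=\Pi[\lambda_j/M,M\lambda_j]$. For $M$ large, (4.4) implies
$$\|g^\sharp\|\lesssim\|G\|+\sum_j\|\Pi_jg^\sharp\|, \tag{4.5}$$
with a constant independent of $M$. In what follows, operators are restricted to times in $[T,T']$.

**Distant times.** By (2.5), the time kernel of $\Pi_j\mathcal D\Pi_k$ has norm
$$O_M\big(\lambda_j(t)^{N/2+1-2m}\lambda_k(t')^{N/2-1}|t-t'|^{-N/2m}\big).$$
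By Schur's test, its restriction to
$$|t-t'|\ge K\max(I_j(t),I_k(t')) \tag{4.6}$$
defines an operator of norm $O_M(K^{-c})$, for some $c>0$.

**Different bubbles.** For $j\ne k$, we claim that $\Pi_j\mathcal D\Pi_k$ has norm $o(1)$. By (2.4), the dyadic blocks of $\mathcal D$ whose radii differ by a factor larger than $K'$ contribute $O(K'^{-1/2})$. The other blocks only involve times with $\lambda_j(t)\approx_{M,K'}\lambda_k(t')$. Now $I_j'=o(1)$, whereas $\lambda_j(t')/\lambda_k(t')$ tends to $0$ or to $\infty$. So these times satisfy (4.6), with $K\to\infty$ as $T_0\to T_+$. The claim follows.

**One bubble.** Fix $j$, and pass to the variables
$$s=\int_T^t\frac{dt}{I_j},\qquad v\mapsto e^{-i\theta_j}v_{1/\lambda_j},\qquad F\mapsto I_je^{-i\theta_j}F_{1/\lambda_j}.$$
These are isometries of $L^2X$ and $L^2Y$ respectively. They transform $\Pi_j$ into $\Pi$, $V_j$ into $V$, and $\mathcal D$ into
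$$\widetilde{\mathcal D}F(s)=-i\int_{s'>s}e^{i(\theta_j(t')-\theta_j(t))}S\Big(\frac{t-t'}{I_j(t)}\Big)F(s')_{\lambda_j(t')/\lambda_j(t)}\,ds' .$$
We claim that $\Pi(\widetilde{\mathcal D}-\mathcal D)\Pi$ has norm $o(1)$. For both operators, the region $s'-s>2K$ is contained in (4.6), and the region $s'-s<1/K$ contributes $O_M(1/K)$. In the remaining region, $I_j\beta_j=o(1)$ implies that the phase factor, the dilation factor and $(t-t')/(I_j(t)(s-s'))$ all tend to $1$. The smooth spatial kernels therefore converge in Hilbert–Schmidt norm, uniformly in $s,s'$. This proves the claim.

Let $v$ be the transform of $\Pi_jg^\sharp$, extended by zero. By (4.4) and the two claims,
$$\|1_{s\ge0}(v-\Pi\mathcal D\Pi Vv)\|\lesssim\|G\|+(\delta_M+o(1))\|g^\sharp\|.$$
Here both terms on the left vanish after the time corresponding to $T'$. For $s<0$, the estimate for distant times gives
$$\|1_{s<0}\Pi\mathcal D\Pi Vv\|\lesssim\|1_{s\le K}v\|+O_M(K^{-c})\|v\| .$$
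By (3.1), we also have $\|\ell(v)\|_{L^2}\lesssim\delta_M\|g^\sharp\|$.

Apply Lemma 4.2 and insert the result into (4.5). Choosing successively $M$, $K$ and $T_0$, we absorb all the terms containing $\|g^\sharp\|$. Finally, $\|1_{s\le K}v\|^2\lesssim_{M,K}\sup_{t\geq T}\|g\|_{\mathcal E}^2\le 1$ by (2.1). Moreover, $s\le K$ implies $t\le T+2KI_1(T)$. We take $L=2K$. ∎

## 5. Asymptotics of the parameters: proof of Theorem 1.3

**Integrability of the errors.** Consider the bounded function
$$\mathcal L=\sum_{j<J}\frac{I_{j+1}}{I_j}\sin\alpha_j .$$
By (3.2), the derivative of its $j$-th term is
$$C_0\frac{\varepsilon_j}{I_j}(\sin^2\alpha_j+\kappa\cos^2\alpha_j)+o(\Theta+\|g\|_X^2)+O(\varepsilon_j^p\beta_j).$$
We have $\beta_j\lesssim\varepsilon_{j-1}/I_j+\Theta+\|g\|_X^2$. For $j\ge2$,
$$\varepsilon_j^p\frac{\varepsilon_{j-1}}{I_j}=\Big(\frac{\varepsilon_j}{I_j}\Big)^p\Big(\frac{\varepsilon_{j-1}}{I_{j-1}}\Big)^{1-p}\Big(\frac{I_j}{I_{j-1}}\Big)^p=o(\Theta).$$
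As $\kappa>1$, it follows that $\mathcal L'\ge(C_0-o(1))\Theta-o(\|g\|_X^2)$. On the other hand, Proposition 4.3 gives $\int_T^{T'}\|g\|_X^2\lesssim1+o(1)\int_T^{T'}\Theta$. Together, these show that
$$\int_{T_0}^{T_+}(\Theta+\|g\|_X^2)\,dt<\infty .$$

By (3.2), $\beta_1$ is then integrable. So $\theta_1$ converges and $I_1\to c_1\in(0,\infty)$. With $\rho_j=C_0\varepsilon_j/I_{j+1}$, and writing $L^1$ for integrable terms, we also obtain
$$(\log I_{j+1})'=\rho_j(\sin\alpha_j+o(1))+L^1,\qquad\theta_{j+1}'=\kappa\rho_j(\cos\alpha_j+o(1))+L^1. \tag{5.1}$$

Suppose $T_+<\infty$. If $J=1$, then $u(t)$ converges in $\mathcal E$, which contradicts maximality. If $J\ge2$, then $\rho_1=C_0\varepsilon_1^{1-p}/I_1$ is bounded. So $I_2$ has a positive limit, which contradicts (1.2). Hence $T_+=\infty$.

**Phases and scales.** Assume by induction that $\theta_j$ converges and that $I_j\sim c_jt^{-\gamma_j}$, where $j<J$. Since $I_{j+1}\to0$, (5.1) forces $\int^\infty\rho_j=\infty$. It also gives $\alpha_j=\psi+o(1)$, where
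$$\psi'=\kappa\rho_j(\cos\psi+o(1)).$$
For large times, $\psi$ cannot stay in an interval on which $|\cos|\ge\delta>0$, and it can cross such an interval in one direction only. Hence $\psi$ converges to a zero of the cosine. The limit $\sin\alpha_j\to1$ would give $I_{j+1}\to\infty$. So $e^{i\alpha_j}\to-i$.

Removing the integrable term in (5.1), we find $\tilde I\sim I_{j+1}$ such that
$$\tilde I'=-(C_0+o(1))\,\tilde I^\kappa I_j^{-\kappa}.$$
Since $1+\kappa\gamma_j=(\kappa-1)\gamma_{j+1}$, integration gives $I_{j+1}\sim c_{j+1}t^{-\gamma_{j+1}}$, with $c_{j+1}^{1-\kappa}=C_0c_j^{-\kappa}/\gamma_{j+1}$. This proves Theorem 1.3. ∎

We will need a finer description of the outer bubble.

**Lemma 5.1.** *If $J\ge2$, then*
$$\int_t^\infty\|g\|_X^2\lesssim t^{-3\gamma/2},\qquad I_1(t)=c_1-c_2t^{-\gamma}+o(t^{-\gamma}),\qquad\theta_1(t)=\theta_1(\infty)+o(t^{-\gamma}).$$

*Proof.* Theorem 1.3 gives
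$$C_0\varepsilon_1\sim\gamma c_2t^{-1-\gamma},\qquad\Theta\lesssim t^{-1-\gamma},\qquad\Xi^2\lesssim t^{-1-3\gamma/2}.$$
Let $z(T)=\int_T^\infty\|g\|_X^2$ and $L_1=2Lc_1$. Letting $T'\to\infty$ in Proposition 4.3 gives
$$z(T)\lesssim T^{-3\gamma/2}+z(T)-z(T+L_1).$$
Thus $z(T+L_1)\le\vartheta z(T)+CT^{-3\gamma/2}$ for some $\vartheta<1$. The first assertion follows by iteration. For the other two, integrate (3.2) with $j=1$, using $\sin\alpha_1\to-1$ and $\cos\alpha_1\to0$. ∎

## 6. Radiation at low frequency: proof of Theorem 1.1

We call a function $v(t,x)$ *non-radiative* if $(v(t),S(t)\phi)\to0$ as $t\to\pm\infty$, for every Schwartz function $\phi$. Uniformly in $\lambda$,
$$|(W_\lambda,S(t)\phi)|=|(W_\lambda^{1+p},S(t)H^{-1}\phi)|\lesssim\|S(t)H^{-1}\phi\|_{p+2}\to0 .$$
The convergence holds because $H^{-1}\phi\in\dot H^m$, by density and (2.1). So $W$ is non-radiative. So is any global solution which is a pure multi-bubble in both directions, and so is its gradient.

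The next lemma says that a non-radiative function is controlled by its source near the origin. Let $P_a(t)=a/(\pi(a^2+t^2))$ be the Poisson kernel. We recall that $P_a*P_b=P_{a+b}$, and that $P_b\le(b/a)P_a$ for $b\ge a$.

**Lemma 6.1.** *For each $\eta\in(0,1)$ there is $\delta>0$ with the following property. Let $v$ be a non-radiative solution of $i\partial_tv-Hv+F=0$ on $\mathbb R$, and let $R_0$ be a large dyadic number. Assume that $|F|\le\delta r^{-2m}|v|$ for $r\ge R_0$, that $\sup_t\|v(t)\|_{L^2(A_R)}\lesssim R^{m-1}$ for $R\geq R_0$, and that*
$$\mathcal N(t)=\|F(t)\|_{L^1(B_{R_0})}+\|F(t)\|_{L^2(1\le r\le R_0)}$$
*is bounded. Then, for $R\ge R_0$,*
$$\|v(t)\|_{L^2(A_R)}\lesssim_{R_0,\eta}R^{2m-N/2+\eta}\,(P_{R^{2m}}*\mathcal N)(t).$$

*Proof.* **Incoming and outgoing waves.** Let $\phi\in C_c^\infty(A_1)$ with $\|\phi\|_2=1$. Fix a small dyadic number $c$, and a finite partition of unity $(\chi_l)$ on $A_1$ whose supports have diameter at most $c$. Let $e_l$ be the direction of a point of $\operatorname{supp}\chi_l$. Take a smooth function $a$ with $a=0$ on $(-\infty,-\frac14]$ and $a=1$ on $[\frac14,\infty)$. Define
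$$\phi^+=\sum_la_l(-i\nabla)(\chi_l\phi),\qquad a_l(\xi)=a(e_l\cdot\xi/\langle\xi\rangle),\qquad\phi^-=\phi-\phi^+ .$$
The multipliers are bounded on $L^2$, and their kernels decay rapidly away from the origin. So $\phi^\pm$ are Schwartz functions, bounded in $L^1\cap L^2$.

Let $|x|\le c$, $x'\in\operatorname{supp}\chi_l$ and $s\ge0$. For $\xi\in\operatorname{supp}a_l$ with $|\xi|\ge2$, we have $e_l\cdot\xi\ge-|\xi|/3$. Hence
$$\big|\nabla_\xi\big((x-x')\cdot\xi-s|\xi|^{2m}\big)\big|\gtrsim1+s|\xi|^{2m-1}.$$
Integration by parts on each dyadic frequency shell shows that $|S(s)\phi^+(x)|\lesssim1$. The same holds for $\phi^-$ when $s\le0$.

Combine this with (2.1) and rescale. Every normalized $\phi\in C_c^\infty(A_R)$ splits as $\phi^++\phi^-$, where, for $\pm s\ge0$,
$$\|S(s)\phi^\pm\|_{L^\infty(B_{cR})}\lesssim R^{2m-N/2}P_{R^{2m}}(s),\qquad\|S(s)\phi^\pm\|_{L^2(A_{R'})}\lesssim(RR')^mP_{(RR')^m}(s).$$

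**Iteration.** Since $v$ is non-radiative,
$$(v(t),\phi)=-i\int_t^\infty(F(s),S(s-t)\phi^+)\,ds+i\int_{-\infty}^t(F(s),S(s-t)\phi^-)\,ds .$$
Consequently, $y_R(t)=\|v(t)\|_{L^2(A_R)}$ satisfies, for $R\ge R_0\ge1/c$,
$$y_R\le C(R_0)R^{2m-N/2}P_{R^{2m}}*\mathcal N+C\delta\,(\mathcal Ky)_R,$$
where
$$(\mathcal Ky)_R=\sum_{R_0\le R'\le R}\Big(\frac{R'}R\Big)^{N/2-2m}P_{R^{2m}}*y_{R'}+\sum_{R'>R}\Big(\frac R{R'}\Big)^mP_{(RR')^m}*y_{R'} .$$
The positive operator $\mathcal K$ is bounded for the norm $\sup_{t,R}R^{1-m}|y_R(t)|$. So $(C\delta\mathcal K)^ny\to0$ if $\delta$ is small.

Let $z_R=R^{2m-N/2+\eta}P_{R^{2m}}*\mathcal N$. The properties of the Poisson kernel give
$$(\mathcal Kz)_R\lesssim\Big(\sum_{R'\le R}(R'/R)^\eta+\sum_{R'>R}(R'/R)^{3m-N/2+\eta}\Big)z_R\lesssim_\eta z_R .$$
Iterating the inequality for $y$ now gives $y\lesssim z$. ∎

*Proof of Theorem 1.1.* By Theorem 1.3, $u$ is global, and its outer bubble converges to some bubble $U_\pm$ as $t\to\pm\infty$. Since $E(u)=JE(W)$, the number $J$ of bubbles is the same at both ends.

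**Step 1. Uniform decay.** We have $\sup_t\sup_{r\ge R}r^D|u|\to0$ as $R\to\infty$. For large $|t|$ this follows from (1.2), (2.1) and the boundedness of the scales. On bounded intervals it follows from compactness in $\mathcal E$.

Apply Lemma 6.1 to $v=\nabla u$ and $F=f'(u)\nabla u$, with $\eta=1/6$. Its other hypotheses follow from (2.1). After integrating in $r$, we obtain, uniformly in $t$ and for $R,r\ge1$,
$$\|\nabla u\|_{L^2(A_R)}\lesssim R^{2m-N/2+1/6},\qquad|u|\lesssim r^{-2D+7/6}. \tag{6.1}$$
Near the origin we still have $|u|\lesssim r^{-D}$. Since $\frac76(1+p)<2$, the functions $f(u(t))$ are dominated by a fixed $L^1$ function.

**Step 2. The case $J=1$.** By (6.1), $u$ and $x\cdot\nabla u$ belong to $L^2$, with uniformly small tails. We may therefore use the virial identity
$$\frac d{dt}\operatorname{Im}\int\bar u\,x\cdot\nabla u=2m\big(\|u\|_{\mathcal E}^2-\|u\|_{p+2}^{p+2}\big).$$
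It follows by differentiating $\operatorname{Im}(\mu^{N/2}u(\mu\,\cdot),u)$ in time, dividing by $\mu-1$, and letting $\mu\to1$.

The differentiated quantity tends to $0$ as $t\to\pm\infty$, because $u(t)\to U_\pm$ in $\mathcal E$. So the right-hand side vanishes at some time $t_0$. As $E(u)=E(W)$, the function $u(t_0)$ is an extremizer of the Sobolev inequality with the same norm as $W$. It is therefore a bubble [L], and $u$ is stationary by uniqueness. From now on we assume $J\ge2$ and seek a contradiction.

**Step 3. The two limits coincide.** For a real function $h\in C_c^\infty(0,\infty)$, let
$$\Phi(t,x)=\int_0^\infty e^{-it\tau}\,\mathsf j(\tau^{1/2m}x)\,h(\tau)\,d\tau,\qquad\Phi_T(t,x)=\Phi\Big(\frac tT,\frac x{T^{1/2m}}\Big),$$
where $\mathsf j(x)$ is the mean of $e^{ix\cdot\omega}$ over the unit sphere. These are free waves with Schwartz data, and $|\Phi|\lesssim\langle t\rangle^{-2}$. Since $u$ and $W$ are non-radiative,
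$$\iint f(u)\overline{\Phi_T}\,dx\,dt=\iint f(W)\overline{\Phi_T}\,dx\,dt=0. \tag{6.2}$$
Divide the first identity by $T$ and let $T\to\infty$. Dominated convergence gives
$$\int f(U_+)\,dx\int_0^\infty\overline{\Phi(t,0)}\,dt+\int f(U_-)\,dx\int_{-\infty}^0\overline{\Phi(t,0)}\,dt=0 .$$
The two time integrals equal $\pm i\int h(\tau)\tau^{-1}d\tau$, which is nonzero for suitable $h$. So $\int f(U_+)=\int f(U_-)$. Since $\int f(e^{i\theta}W_\lambda)=e^{i\theta}\lambda^D\int W^{1+p}$, we get $U_+=U_-$. By symmetry we may assume $U_\pm=W$. Then $c_1=1$, and $c_2$ is the same at both ends.

**Step 4. The source near the origin.** Let $F=f(u)-f(W)$. For large $|t|$, with the notation of Section 3 at either end,
$$|f(u)-f(U_1)|\lesssim\sum_{j\ge2}(w_j+w_j^{1+p})+(1+r^{-2m})|g| .$$
Fix $R\geq1$. In $L^1(B_R)\cap L^2(1\le r\le R)$, the right-hand side is $O_R(\varepsilon_1+\|g\|_X)$. By Lemma 5.1, applied to $u(t)$ and to $\bar u(-t)$, we have in this norm
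$$F(t)=\frac{c_2}{2m}|t|^{-\gamma}f'(W)\Lambda W+o(|t|^{-\gamma})+O_R(\|g\|_X)\qquad(t\to\pm\infty). \tag{6.3}$$
On bounded time intervals, $F$ is bounded in the same norm. By Lemma 5.1 again, and because $\gamma<2$,
$$\int_{T\le|t|\le2T}\|g\|_X\,dt\lesssim T^{1/2-3\gamma/4}=o(T^{1-\gamma}). \tag{6.4}$$

Choose $\sigma\in(|1-\gamma|,1)$ and $\eta\in(0,1)$ such that
$$b:=2m(1-\sigma)-\tfrac76p-\eta>0 .$$
This is possible because $\gamma>p$, and $2m(2-\gamma)\ge\frac43>\frac76p$. Define the weight
$$\omega_T(t)=\min\big(\langle t\rangle/T,\ T/\langle t\rangle\big)^\sigma.$$
Since $\sigma>|1-\gamma|$, we have $\int\omega_T\langle t\rangle^{-\gamma}dt\lesssim T^{1-\gamma}$. Bounded times contribute $o(T^{1-\gamma})$ to this integral. By (6.4) and dyadic summation, the two error terms in (6.3) have integral $o(T^{1-\gamma})$ against $\omega_T$.

**Step 5. Choice of the test wave.** We require $\int h=0$ and, if $m=2$, also $\int h(\tau)\tau^{1/2}d\tau=0$. Since $\mathsf j(x)=1-|x|^2/2N+O(|x|^4)$, this gives $\Phi=O(|t|+|x|^{2m})$. Hence, for $R\ge1$,
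$$\sup_{B_{2R}}|\Phi_T(t,\cdot)|\lesssim\min\Big(\frac{|t|+R^{2m}}T,\ 1,\ \frac T{|t|}\Big)=:m_{R,T}(t). \tag{6.5}$$
The classical formulas for the cosine transform of a power give
$$\mathcal I:=\int_{\mathbb R}|t|^{-\gamma}\Phi(t,0)\,dt=\begin{cases}2\Gamma(1-\gamma)\sin\frac{\pi\gamma}2\displaystyle\int h(\tau)\tau^{\gamma-1}d\tau,&\gamma\ne1,\\[2mm]-2\displaystyle\int h(\tau)\log\tau\,d\tau,&\gamma=1.\end{cases}$$
The constant in the first line is nonzero for $0<\gamma<2$. When $m=2$, we have $\gamma=8/(N-12)\neq3/2$. So $\mathcal I$ is linearly independent of the conditions imposed on $h$, and we can arrange that $\mathcal I\ne0$.

**Step 6. The far field is negligible.** By (6.1), we have $|F|\lesssim r^{-4m+7p/6}|u-W|$ for $r\geq1$. So Lemma 6.1 applies to $v=u-W$, with the $\eta$ of Step 4 and some fixed $R_0$. By Step 4, $\int\omega_T\mathcal N\lesssim T^{1-\gamma}$.

We claim that
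$$P_{R^{2m}}*m_{R,T}\lesssim R^{2m\sigma}\omega_T .$$
At a time $s$ with $\langle s\rangle\le T$, use $m_{R,T}(t)\le((|t|+R^{2m})/T)^\sigma$. If $\langle s\rangle>T$, use $m_{R,T}(t)\lesssim\langle t-s\rangle^\sigma\omega_T(s)$. In both cases the claim follows from $\int P_a\langle t\rangle^\sigma dt\lesssim a^\sigma$, valid for $a\geq1$.

For dyadic $R_1\ge R_0$, the Cauchy–Schwarz inequality on each annulus now gives
$$
\begin{aligned}
\iint_{r\ge R_1}|F\Phi_T|&\lesssim\sum_{R\ge R_1}R^{N/2}\,R^{-4m+7p/6}\,R^{2m-N/2+\eta}\int m_{R,T}\,(P_{R^{2m}}*\mathcal N)\,dt\\
&\lesssim R_1^{-b}\,T^{1-\gamma},
\end{aligned}\tag{6.6}
$$
with a constant independent of $R_1$ and $T$.

**Step 7. Conclusion.** On $B_{R_1}$ we have $|\Phi_T|\lesssim_{R_1}\omega_T$. So bounded times and the errors in (6.3) contribute $o(T^{1-\gamma})$ to $\iint_{r<R_1}F\overline{\Phi_T}$. In the main term, rescale time by $T$. By (6.5), the resulting integrand is dominated by a multiple of the integrable function $|t|^{-\gamma}\min(|t|,|t|^{-1})$. Hence
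$$\lim_{T\to\infty}T^{\gamma-1}\iint_{r<R_1}F\overline{\Phi_T}=\frac{c_2}{2m}\,\mathcal I\int_{B_{R_1}}f'(W)\Lambda W\,dx .$$
By (6.2) and (6.6), this limit is $O(R_1^{-b})$. Letting $R_1\to\infty$, we obtain
$$0=\frac{c_2}{2m}\,\mathcal I\int f'(W)\Lambda W\,dx=-\frac{c_2D}{2m}\,\mathcal I\int W^{1+p}dx .$$
This is impossible, since $c_2>0$ and $\mathcal I\ne0$. ∎

*Proof of Corollary 1.2.* The first assertion is Theorem 1.1. For the second, $S(t)v\to0$ in $L^{p+2}$, so the energy decouples:
$$JE(W)=E(u)=J'E(W)+\tfrac12\|v\|_{\dot H^m}^2 .$$
If $J'=J$, then $v=0$ and $u$ is pure in the future, which is excluded. Hence $J'\le J-1$, and the bound on $v$ follows. ∎
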